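\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb H}
\newcommand{\Oc}{\mathbb O}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\He}{\mathcal H}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Pf}{{\em Proof}. }
\newcommand{\EPf}{\hfill$\square$}

\title{Tight submanifolds of highest codimension are symmetric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{53C40, 53C42, 53C35, 53A20}

\keywords{Symmetric submanifolds; tight immersions; Veronese submanifolds;
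almost symmetric submanifolds}

\begin{document}

\begin{abstract}
We bound the codimension of a tight immersion of a compact manifold in terms
of its dimension and connectivity. Apart from convex hypersurfaces, the bound
is attained only by affine images of the symmetric embeddings of the real,
complex and quaternionic projective spaces and of the Cayley plane.
\end{abstract}

\maketitle

\section{Introduction}

A submanifold of Euclidean space is \emph{(extrinsically) symmetric} when the
reflection in each of its affine normal spaces maps it onto itself.
Ferus~\cite{Fe} proved that the compact ones are orbits of s-representations,
and thereby classified them. One would like to know how much of the definition
can be given up without losing this rigidity. Gorodski and
Olmos~\cite{GO1,GO2} allowed each reflection to fix one tangent direction. The
resulting \emph{almost symmetric} submanifolds are either homogeneous or swept
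out by symmetric submanifolds along an essentially arbitrary curve. In this
paper we assume no isometries at all, and we retain only one global
consequence of symmetry.

An immersion of a compact connected manifold $M$ into $\R^N$ is \emph{tight}
if every height function which is a Morse function has exactly
$\dim H_k(M;\Z_2)$ critical points of index $k$, for all $k$. It is
\emph{full} if its image lies in no affine hyperplane. Compact symmetric
submanifolds are tight~\cite{TK}. Tightness is an affine notion, and it is far
more flexible than its conformal counterpart, tautness, for which there are
analyticity and finiteness theorems~\cite{Wi}. Nevertheless,
Kuiper~\cite{Ku2} found that it limits the codimension, and that the limit
drops when Betti numbers vanish. This raises the problem of finding the
highest codimension compatible with the topology, and the submanifolds that
realize it.

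The natural candidates are the following. Let $\F$ be one of $\R$, $\C$, $\Q$,
$\Oc$, let $d=\dim_{\R}\F$, and let $m\geq2$, with $m=2$ if $\F=\Oc$. The
Hermitian idempotent matrices of order $m+1$ and trace one over $\F$ form a
copy of $\F P^m$. It is a full symmetric submanifold of the affine space of
Hermitian matrices of trace one, and we call it a \emph{Veronese submanifold}.
Its dimension is $n=dm$ and its codimension is $m+d\binom m2=g(n)$, where we
set, for any positive integer~$d$,
\[ g(n)=g_d(n)=\frac{n(n-d+2)}{2d}. \]

We shall prove:

\begin{thm}\label{main}
Let $M$ be a compact connected $n$-manifold, let $1\leq d\leq n$, and assume
that $H_k(M;\Z_2)=0$ for $0<k<d$. Let $f:M\to\R^N$ be a full tight smooth
immersion. Then:
\begin{enumerate}
\item[1.] The codimension $N-n$ is at most $g_d(n)$.
\item[2.] Suppose $d<n$ and $N-n=g_d(n)$. Then $n=dm$, and either
$d\in\{1,2,4\}$ or $(d,m)=(8,2)$. Further, $f$ is an embedding, and an affine
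transformation carries $f(M)$ onto the Veronese submanifold $\F P^m$, where
$\dim_{\R}\F=d$.
\end{enumerate}
Conversely, every affine image of a Veronese submanifold satisfies the
hypotheses and attains the bound.
\end{thm}

For instance, a full tight immersion of a simply connected $n$-manifold,
$n>2$, has codimension at most $n^2/4$, and equality singles out the standard
$\C P^{n/2}$. For $3$-connected manifolds with $n>4$ the bound is $n(n-2)/8$,
and equality singles out the standard $\Q P^{n/4}$. In
section~\ref{construction} we use the almost symmetric submanifolds
of~\cite{GO2} to show that rigidity is lost in codimension $g(n-d)$.

Some cases of Theorem~\ref{main} are classical. For $d=n$ one gets the convex
hypersurfaces of Chern and Lashof~\cite{CL}. For $d=1$ the bound is Kuiper's,
and the rigidity is due to Kuiper~\cite{Ku1} for surfaces and to Little and
Pohl~\cite{LP} in general. For $n=2d$ the bound is again Kuiper's, and the
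uniqueness of the projective planes is a problem that goes back to
him~\cite{Ku2,Ku3}. It was pursued in~\cite{Th} and in~\cite{NT}, where in
particular the complex projective plane is characterized. To our knowledge,
both parts of the theorem are new for $d\geq2$ and $n>2d$. Our proof covers
all cases with $d<n$ at once.

If $d\geq2$, the rigidity has a purely local source. View $\R^N$ inside
$\R P^N$, and call the image of a Veronese submanifold under a projective
transformation a \emph{projective Veronese submanifold}.

\begin{thm}\label{local}
Let $M$ be a connected full $n$-dimensional submanifold of $\R^N$, not
necessarily complete, and let $2\leq d<n$. Assume that at each point some
shape operator is definite, and that every singular semidefinite shape
operator has a kernel of dimension at least $d$. Then all first normal spaces
have dimension at most $g_d(n)$. If equality holds at every point, then $M$ is
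an open subset of a projective Veronese submanifold.
\end{thm}

For a submanifold of a sphere, the assumption just says that the least
principal curvature in each normal direction has multiplicity at least $d$.
In contrast with Ferus' local characterization of symmetric submanifolds, no
derivative of the second fundamental form is involved. Compare
also~\cite{OR}, where the real Veronese submanifolds are characterized by
their normal holonomy and codimension.

The reduction to a linear space of quadratic forms and the use of contact sets
of supporting hyperplanes come from Kuiper. There is also a close analogy with
algebraic geometry. When $d$ divides $n$, the number $n+g_d(n)$ is Zak's bound
for smooth varieties of secant defect $d$, and our models complexify to Scorza
varieties~\cite{Za}. As in~\cite{LP} and~\cite{Za}, we recover the submanifold
from the quadrics that it contains. For $d\geq2$, Proposition~\ref{rigid}
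below is a smooth real counterpart of rigidity theorems of
Landsberg~\cite{La} and Hwang and Yamaguchi~\cite{HY}; we prove it directly.

\section{Preliminary material}

All manifolds and maps are $C^\infty$. A \emph{form} is a real symmetric
bilinear form, which we identify with its quadratic form. From now on,
\emph{definite} and \emph{semidefinite} are meant in the positive sense. An
\emph{ellipsoid} is the projectivized null cone of a Lorentzian form on a
space of dimension at least~$3$.

Let $\F$ and $m$ be as in the introduction, and put $n=dm$. Denote by
$\He=\He_m(\F)$ the space of forms
\[ x\mapsto\sum_i a_i|x_i|^2+\sum_{i<j}\langle a_{ij},x_i\bar x_j\rangle
\qquad(a_i\in\R,\ a_{ij}\in\F) \]
on $\F^m$. By a \emph{line} in $\F^m$ we mean a subspace $x\F$, $x\neq0$, if
$\F$ is associative. The lines in $\Oc^2$ are $\Oc\times\{0\}$ and the
subspaces $\{(ay,y):y\in\Oc\}$ for $a\in\Oc$. Let $\epsilon_x\in\He^*$ be the
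evaluation at $x$; it can be identified with the matrix $(x_i\bar x_j)$. The
following facts are standard (see~\cite{CR,FK}). For $\F=\Oc$, the first three
follow from the fact that a traceless member of $\He$, regarded as an
operator, has scalar square.
\begin{enumerate}
\item[(H1)] The lines are the fibers of the Hopf map
$\F^m\setminus\{0\}\to\F P^{m-1}$. We have $\epsilon_x=\epsilon_y$ exactly
when $x$ and $y$ have the same norm and lie on a common line. The map
$x\mapsto[\epsilon_x]$ induces an embedding of $\F P^{m-1}$ into the ellipsoid
$\tr P^2=(\tr P)^2$ of $\PP(\He^*)$.
\item[(H2)] Regarded as a space of symmetric operators, $\He$ contains the
orthogonal projections onto lines and the inverses of its invertible members.
If $\F$ is associative, $\He$ consists of all forms that are invariant under
right multiplication by unit scalars.
\item[(H3)] For $r=1$ or $r=m-1$, the semidefinite members of rank $dr$ form a
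submanifold $C_r$ of $\He$. We have $\dim C_1=n-d+1$, and $C_{m-1}$ is a
hypersurface. The kernel $W$ of $B\in C_r$ is a union of lines, and
$T_BC_r=\{A\in\He:A|_W=0\}$, where $A|_W$ is the restriction to $W\times W$.
\item[(H4)] The closure of $\{[1,x,\epsilon_x]:x\in\F^m\}$ in
$\PP(\R\oplus\F^m\oplus\He^*)$ is a projective Veronese submanifold.
\end{enumerate}

\begin{lem}\label{cubic}
Suppose $d\geq2$. Let $W$ be a subspace of $\F^m$ which is a union of lines,
and let $c$ be a symmetric trilinear form on $W$. If $c(X,\cdot,\cdot)$ is the
restriction of a member of $\He$ for all $X\in W$, then $c=0$.
\end{lem}

\Pf Given a unit vector $X\in W$, take a unit vector $Y\perp X$ on the same
line. On that line every member of $\He$ is a multiple of the inner product.
Hence $c(X,X,X)=c(X,Y,Y)=c(Y,X,Y)=0$. \EPf

\medskip

Now let $d$ be any positive integer. A linear space $\A$ of forms on a real
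vector space $T$ of dimension $n\geq1$ will be called \emph{$d$-admissible} if
it contains a definite form and each singular semidefinite member has a kernel
of dimension at least $d$. The zero form shows that $n\geq d$. Fix a definite
$I\in\A$, and compute eigenvalues and orthogonal complements with respect to
it. Then the least eigenvalue of every member of $\A$ has multiplicity at
least $d$.

Choose a singular semidefinite $B_0\in\A$ whose kernel $E$ has the smallest
possible dimension $e\geq d$, and put $F=E^\perp$. Each $A\in\A$ has blocks
$A|_E$, $\beta_A:E\to F^*$ and $A_F:F\to F^*$. Set
\[ \B=\{\beta_A:A\in\A\},\qquad \A_E=\{A\in\A:E\subset\ker A\}, \]
and regard $\A_E$ as a space of forms on $F$.

\begin{lem}\label{face}
With the notation above:
\begin{enumerate}
\item[(a)] If $E\neq T$, then $\A_E$ is $d$-admissible.
\item[(b)] Let $A\in\A$, and let $B\in\A_E$ be definite on $F$. There is a
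smooth function $\lambda$ with $\lambda(0)=0$ such that, for small $t$,
\begin{equation}\label{schur}
tA|_E-\lambda(t)I|_E=t^2\,\beta_A^*\bigl(B+tA_F-\lambda(t)I_F\bigr)^{-1}\beta_A.
\end{equation}
\item[(c)] Every $A|_E$ is a multiple of $I|_E$. For each nonzero $x\in E$,
the map $\beta\mapsto\beta x$ is injective on $\B$.
\end{enumerate}
\end{lem}

\Pf The form $B_0$ is definite on $F$. Let $B\in\A_E$ be semidefinite, with
kernel $E'\supsetneq E$ in $T$. For $s>0$ the form $B-sB_0$ is negative on
$E'\setminus E$, so its least eigenvalue is negative. This eigenvalue has
multiplicity at least $d$ and tends to $0$ with $s$. In addition, $0$ is an
eigenvalue of $B-sB_0$ of multiplicity at least $e$. Letting $s\to0$ we get
$\dim E'\geq e+d$, which is~(a).

In the situation of (b), exactly $e$ eigenvalues of $B+tA$ are close to $0$,
and the remaining ones are larger. By the choice of $e$, the least eigenvalue
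has multiplicity at least $e$. So these $e$ eigenvalues coincide, and their
common value $\lambda(t)$ is smooth in~$t$. The form $B+tA-\lambda(t)I$ has a
kernel of dimension $e$ and is definite on $F$. Therefore its Schur complement
on $E$ vanishes, and this is~(\ref{schur}).

Differentiating~(\ref{schur}) at $t=0$ gives $A|_E=\lambda'(0)I|_E$. Suppose
that $\beta_Ax=0$. Subtracting a multiple of $I$, which does not change
$\beta_A$, we may assume $A|_E=0$. Evaluation of~(\ref{schur}) on $x$ gives
$\lambda(t)=0$. Thus the right hand side of~(\ref{schur}) vanishes, and
$\beta_A=0$ because the middle factor is definite. \EPf

\begin{cor}\label{bound}
A $d$-admissible space satisfies $\dim\A\leq g(n)$. If equality holds and
$n>d$, then $e=d$, $n\geq2d$, $\dim\A_E=g(n-d)$ and $\dim\B=n-d$.
\end{cor}

\Pf The function $g$ is strictly increasing on $[d,\infty)$, and it satisfies
$g(d)=1$ and $g(n)=g(n-d)+n-d+1$. If $E=T$, then $\A=\R I$ by
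Lemma~\ref{face}(c), so the bound holds, with equality only for $n=d$.
Otherwise $n-e\geq d$ by Lemma~\ref{face}(a). Part~(c) and induction on $n$
yield
\[ \dim\A=1+\dim\B+\dim\A_E\leq1+(n-e)+g(n-e)\leq g(n). \]
The assertions about equality can be read from this chain. \EPf

\medskip

In the appendix we show that equality with $n>d$ occurs only for the
spaces~$\He_m(\F)$.

Next consider an immersion $f:M^n\to\R^N$. Let $S$ be the
$(N+1)$-dimensional space of affine functions on $\R^N$. For $u\in S$ and
$x\in M$ we write $u(x)$ for $u(f(x))$, and we define $\hat x\in S^*$ by
$\hat x(u)=u(x)$. Then $\PP(S^*)$ is the projective completion of $\R^N$, and
$f(x)=[\hat x]$. The spaces
\[ S_p=\{u\in S:u(p)=0,\ du_p=0\} \]
have dimension $N-n$ and form a copy of the normal bundle. Denote by $h_p(u)$
the Hessian of $u\in S_p$ at $p$, and put $\A_p=h_p(S_p)$. The members of
$\A_p$ are the forms associated to the shape operators at $p$, so $\dim\A_p$
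is the dimension of the first normal space.

Let $(p(t),u(t))$ be a curve with $u(t)\in S_{p(t)}$, starting at $(p,u)$ with
velocity $(X,\dot u)$. Differentiation of the equations of $S_{p(t)}$ gives
\begin{equation}\label{var1}
\dot u(p)=0,\qquad d\dot u_p=-h_p(u)(X,\cdot).
\end{equation}
If $X\in\ker h_p(u)$, it follows that $\dot u\in S_p$, and in local
coordinates
\begin{equation}\label{var2}
\frac{d}{dt}\Big|_{t=0}h_{p(t)}(u(t))=D^3u_p(X,\cdot,\cdot)+h_p(\dot u).
\end{equation}

The next lemma is essentially due to Kuiper~\cite{Ku2}.

\begin{lem}\label{tight}
Let $f$ be as in Theorem~\ref{main}, and let $U$ be the set of points $p$ such
that $\A_p$ contains a definite form. Then $U$ is open and non-empty, and for
$p\in U$:
\begin{enumerate}
\item[(a)] If $u\in S_p$ and $h_p(u)$ is semidefinite, then $u\geq0$ on $M$.
\item[(b)] The map $h_p$ is injective.
\item[(c)] The space $\A_p$ is $d$-admissible.
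\end{enumerate}
\end{lem}

\Pf Morse functions are dense in $S$, and a nondegenerate critical point
persists, with its index, under small perturbations. By tightness, a Morse
function in $S$ has only one local minimum and no critical point of index
$1,\ldots,d-1$. Hence no member of $S$ has a nondegenerate critical point of
such an index, and every nondegenerate local minimum of a member of $S$ is an
absolute minimum.

The set $U$ is open, and it contains the minimum point of any Morse function
in~$S$. Let $p\in U$ and take $v\in S_p$ with $h_p(v)$ definite. In~(a) we
have $u+sv\geq0$ for all $s>0$, so $u\geq0$. If $h_p(u)=0$, then (a) applies
to $\pm u$, and $u=0$ by fullness. Finally, if $h_p(u)$ is semidefinite with a
kernel of dimension $k\geq1$, then $h_p(u-sv)$ is nondegenerate of index $k$
for small $s>0$. Therefore $k\geq d$. \EPf

\section{Characterization of Veronese submanifolds}

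The purpose of this section is to prove the following local result, from which
we then deduce Theorem~\ref{local}.

\begin{prop}\label{rigid}
Let $f:M^n\to\R^N$ be an immersion. Assume that, for all $p\in M$, the map
$h_p$ is injective and a linear isomorphism $T_pM\cong\F^m$ carries $\A_p$
onto $\He_m(\F)$, where $m\geq2$. If $\F=\R$, assume also that each $u\in S_p$
with semidefinite Hessian is non-negative near $p$. Then every point of $M$
has a neighborhood which is mapped onto an open subset of a projective
Veronese submanifold.
\end{prop}

We may assume that $M$ is a coordinate ball and that $f$ is an embedding. The
map $p\mapsto\A_p$ is smooth and takes values in a single orbit of $GL(n,\R)$
in a Grassmannian. After shrinking $M$, we can thus choose the identifications
$T_pM=\F^m$ and $S_p=\A_p=\He$ to depend smoothly on $p$. For $r=1$ or
$r=m-1$, the set
\[ Z_r=\{(p,u)\in M\times S: u\in S_p,\ h_p(u)\in C_r\} \]
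is then a smooth bundle over $M$ with fiber $C_r$. Let $\pi:Z_r\to S$ be the
projection $\pi(p,u)=u$.

\begin{lem}\label{contact}
The kernel of $d\pi$ at $(p,u)$ is $\ker h_p(u)\times\{0\}$. In particular
$\pi$ has constant rank, and the component of $\pi^{-1}(u)$ through $(p,u)$
has the form $Y\times\{u\}$, where $Y=Y(p,u)$ is a submanifold of $M$ with
$T_yY=\ker h_y(u)$ for all $y\in Y$. Moreover, there is a subspace
$\Lambda=\Lambda(p,u)$ of $S^*$ such that:
\begin{enumerate}
\item[(a)] $\hat y\in\Lambda$ for all $y\in Y$.
\item[(b)] $\dim\Lambda=d+2$ if $r=m-1$, and $\dim\Lambda=N-n$ if $r=1$.
\item[(c)] $\Lambda$ annihilates every $v\in S_p$ such that $h_p(v)$ restricts
to zero on $T_pY$.
\end{enumerate}
\end{lem}

\Pf Write $W=\ker h_p(u)$. If $(X,0)$ is tangent to $Z_r$, then $X\in W$
by~(\ref{var1}). Conversely, given $X\in W$, take a curve in $Z_r$ with
initial velocity of the form $(X,\dot u)$. Then $\dot u\in S_p$. Since the
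Hessian has constant rank along the curve, its derivative restricts to zero on
$W$. So~(\ref{var2}) gives
\[ D^3u_p(X,\cdot,\cdot)|_W=-h_p(\dot u)|_W. \]
We claim that $D^3u_p$ vanishes on $W$. For $d\geq2$ this is
Lemma~\ref{cubic}. For $d=1$ it holds because
$u(p+tX)=\frac16t^3D^3u_p(X,X,X)+O(t^4)$ is non-negative for small $t$ of
either sign. Hence $h_p(\dot u)|_W=0$. By~(H3), the vector $(0,\dot u)$ is
tangent to $Z_r$, and therefore so is $(X,0)$. This determines the kernel of
$d\pi$.

By the rank theorem, the image of $d\pi$ is constant along $Y\times\{u\}$. Let
$\Lambda$ be its annihilator. Now (a) is the first equation in~(\ref{var1}),
applied at $(y,u)$, and (c) follows from~(H3). The rank of $\pi$ is
$n+\dim C_r-(n-dr)$. This equals $N-1-d$ if $r=m-1$ and $n+1$ if $r=1$, which
proves~(b). \EPf

\medskip

For a line $E$ in $T_pM$, let $u_{p,E}\in S_p$ be the function whose Hessian
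is the orthogonal projection onto $E^\perp$. We call
\[ L(p,E)=Y(p,u_{p,E}) \]
a \emph{leaf}, and we put $\Lambda(p,E)=\Lambda(p,u_{p,E})$. A leaf is a
connected $d$-dimensional submanifold, all its tangent spaces are lines, and
$T_pL(p,E)=E$.

\begin{lem}\label{sweep}
Every $x_0\in M$ has a neighborhood $\Omega$ such that, for each $p\in\Omega$,
there is a submersion $E_p:\Omega\setminus\{p\}\to\F P^{m-1}$ with the
following properties.
\begin{enumerate}
\item[(a)] The point $x$ lies on the leaf $L(p,E_p(x))$, and the tangent space
of this leaf at $x$ is $\ker(dE_p)_x$.
\item[(b)] The restriction of $\hat x$ to $S_p$ is a nonzero multiple of
$\epsilon_z$, where $z$ is any nonzero vector in $E_p(x)$.
\item[(c)] If $z_0\neq0$ and $p=x_0-sz_0$, then $\ker(dE_p)_{x_0}$ converges
to the line containing $z_0$ as $s\to0^+$.
\end{enumerate}
\end{lem}

\Pf Give $Z_{m-1}$ a Riemannian metric. For a unit vector $z\in T_pM$ on the
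line $E$, consider the geodesic of the fiber of $\pi$ that starts at
$(p,u_{p,E})$ with velocity $(z,0)$. Its projection $c(p,z,t)$ to $M$ lies in
$L(p,E)$, and it is smooth in all variables for $p$ near $x_0$ and $t$ small.
Write $c(p,z,t)=p+t\,b(p,z,t)$, where $b$ is smooth and $b(p,z,0)=z$. In polar
coordinates centered at $p$, the map $c(p,\cdot,\cdot)$ is
\[ (z,t)\mapsto\bigl(b/|b|,\ t|b|\bigr). \]
This map restricts to a diffeomorphism of spheres for $t=0$, and its
differential is invertible there. By compactness, it takes a neighborhood of
$\{t=0\}$ diffeomorphically onto $S^{n-1}\times(-\delta,\delta)$, where
$\delta>0$ can be chosen independent of $p$ near $x_0$.

Take $\Omega$ of diameter less than $\delta$. Each
$x\in\Omega\setminus\{p\}$ is then $c(p,z,t)$ for a unique $(z,t)$ in that
neighborhood with $t>0$, and we let $E_p(x)$ be the line containing $z$. This
is a submersion whose level sets are $d$-dimensional and contained in the
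corresponding leaves, whence~(a). In the situation of (c) we have $t\to0$ and
$z\to z_0/|z_0|$, so the assertion follows from the continuity of $\ker d\pi$.

By Lemma~\ref{contact}, the restriction of $\hat x$ to $S_p$ vanishes on
$\ker\epsilon_z$, so it is a multiple of $\epsilon_z$. If $\Omega$ is small,
then for every $p\in\Omega$ the function in $S_p$ whose Hessian is the inner
product is positive on $\Omega\setminus\{p\}$. Hence the multiple is not zero.
\EPf

\begin{lem}\label{quadric}
Each leaf $L(p,E)$ is an open subset of an ellipsoid in $\PP(\Lambda(p,E))$.
\end{lem}

\Pf Write $L$ and $\Lambda$ for short, and fix $x_0\in L$. Since $m\geq2$,
there is a line in $T_{x_0}M$ other than $T_{x_0}L$, and the two lines meet
only at $0$. By Lemma~\ref{sweep}(c) we can choose $q\neq x_0$ near $x_0$ such
that the restriction of $E_q$ to $L$ is an immersion near~$x_0$.

Let $R:\Lambda\to S_q^*$ be the restriction map. By Lemma~\ref{sweep}(b) and
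(H1), the map $x\mapsto[R\hat x]$ immerses a neighborhood of $x_0$ in $L$ into
the intersection of $\PP(R\Lambda)$ with an ellipsoid. Such an intersection is
empty, or has at most two points, or is an ellipsoid of dimension
$\dim R\Lambda-2$. As $\dim L=d\geq1$ and $\dim\Lambda=d+2$, the last case
occurs and $R$ is injective. Pulling back by $R$, we see that $L$ agrees near
$x_0$ with an ellipsoid in $\PP(\Lambda)$. An ellipsoid is determined by any
non-empty open subset, and $L$ is connected. The lemma follows. \EPf

\medskip

{\em Proof of Proposition~\ref{rigid}}. The idea is to send to infinity a
hyperplane with a large contact set, so that the leaves through a point become
paraboloids.

Fix $x_0\in M$, let $\Omega$ be as in Lemma~\ref{sweep}, and choose
$p\in\Omega\setminus\{x_0\}$. Put $E_0=E_p(x_0)$ and
$E_1=T_{x_0}L(p,E_0)$. Let $u_0\in S_{x_0}$ be the function whose Hessian is
the orthogonal projection onto $E_1$. Then $(x_0,u_0)\in Z_1$, and we set
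$Y_0=Y(x_0,u_0)$ and $\Lambda_0=\Lambda(x_0,u_0)$. Since
$T_{x_0}Y_0=E_1^\perp$ is complementary to $\ker(dE_p)_{x_0}$, the restriction
of $E_p$ to $Y_0$ is a local diffeomorphism at~$x_0$. So for every line $E$ in
a neighborhood $\mathcal U$ of $E_0$, the leaf $L(p,E)$ contains a point
$y=y(E)$ of $Y_0$, with $y(E_0)=x_0$.

Let $E\in\mathcal U$, and let $(\cdot,\cdot)$ be a Lorentzian form on
$\Lambda(p,E)$ that defines the ellipsoid of Lemma~\ref{quadric}. Since
$u_0\in S_y$, the linear function $u_0$ on $\Lambda(p,E)$ vanishes on the
tangent hyperplane to the null cone at $\hat y$. Thus it is a multiple of
$(\cdot,\hat y)$. For $E=E_0$ the multiple is nonzero, because $h_{x_0}(u_0)$
is definite on $E_1$. Independent null vectors of a Lorentzian form are never
orthogonal, and hence $u_0(p)\neq0$. Keeping $Y_0$ and $\Lambda_0$, we rescale
$u_0$ so that $u_0(p)=1$. In particular the multiple is nonzero for all
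$E\in\mathcal U$.

For $z\in T_pM$, let $z^\sharp\in S^*$ be the derivative of
$x\mapsto\hat x/u_0(x)$ at $p$ in the direction~$z$. The map
$z\mapsto z^\sharp$ is linear and injective, and the annihilator of $S_p$ is
$\R\hat p\oplus(T_pM)^\sharp$. If $E\in\mathcal U$, then $E^\sharp$ is tangent
to the null cone at $\hat p$ and is killed by $u_0$. So it is the orthogonal
complement of $\hat p$ and $\hat y$ in $\Lambda(p,E)$. It follows that the
null vectors of $\Lambda(p,E)$ on which $u_0=1$ are precisely
\begin{equation}\label{parab}
\hat p+z^\sharp+q(z)\,\hat y,\qquad z\in E,
\end{equation}
where $q(z)=-(z^\sharp,z^\sharp)/2(\hat p,\hat y)$.

For $z\in E$ and $t$ small, the vector
$\hat p+tz^\sharp+t^2q(z)\hat y$ equals $\hat x(t)/u_0(x(t))$, where $x(t)$ is
a curve in $L(p,E)$ with $x(0)=p$ and $x'(0)=z$. Evaluating on $v\in S_p$ and
comparing the terms of order two, we obtain $q(z)v(y)=\frac12h_p(v)(z,z)$.
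Denote by $R_0:\Lambda_0\to S_p^*$ the restriction map. Since
$\hat y\in\Lambda_0$, we have shown that
\begin{equation}\label{axis}
R_0\bigl(q(z)\hat y\bigr)=\tfrac12\epsilon_z
\end{equation}
for all $z$ on the lines of $\mathcal U$. These vectors $z$ fill a set with
non-empty interior in $T_pM$, so the corresponding $\epsilon_z$ span $S_p^*$.
Hence $R_0$ is onto, and it is an isomorphism because
$\dim\Lambda_0=N-n=\dim S_p^*$. Consequently
\[ \R\oplus T_pM\oplus S_p^*\to S^*,\qquad
(s,z,\epsilon)\mapsto s\hat p+z^\sharp+\tfrac12R_0^{-1}\epsilon \]
is a linear isomorphism. By~(H4) it determines a projective Veronese
submanifold $\mathcal V$ of $\PP(S^*)$. By~(\ref{axis}) it takes
$(1,z,\epsilon_z)$ to the vector~(\ref{parab}) whenever $z\in E\in\mathcal U$.

Since $\mathcal V$ is closed, it contains the whole ellipsoid of $L(p,E)$ for
every $E\in\mathcal U$. These leaves cover the neighborhood
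$E_p^{-1}(\mathcal U)$ of $x_0$. As $\dim\mathcal V=n$, this neighborhood is
an open subset of $\mathcal V$. \EPf

\begin{rmk}\label{unique}
Projective Veronese submanifolds are compact, connected and real analytic. So
two of them which have the same dimension and share a non-empty open subset
coincide.
\end{rmk}

{\em Proof of Theorem~\ref{local}}. The hypothesis says that each $\A_p$ is
$d$-admissible, so the bound is Corollary~\ref{bound}. Suppose equality holds
everywhere. By Theorem~\ref{extremal}, each $\A_p$ is equivalent to
$\He_m(\F)$. The kernels $K_p$ of the maps $h_p$ form a smooth subbundle of
$M\times S$. Given $u\in K_p$ and $X\in T_pM$, choose a curve in this
subbundle through $(p,u)$, with velocity $(X,\dot u)$. By~(\ref{var2}),
\[ D^3u_p(X,\cdot,\cdot)=-h_p(\dot u)\in\A_p. \]
Lemma~\ref{cubic} gives $D^3u_p=0$, and thus $\dot u\in K_p$ for every such
curve. This shows that $K_p$ does not depend on $p$. Its members then vanish
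on $M$, and $K_p=0$ by fullness. Proposition~\ref{rigid} and
Remark~\ref{unique} finish the proof. \EPf

\section{Tight immersions of highest codimension}

Here we prove Theorem~\ref{main}. For $p$ in the set $U$ of
Lemma~\ref{tight}, the space $\A_p$ is $d$-admissible and has dimension
$N-n$. So part~1 follows from Corollary~\ref{bound}.

Assume now that $d<n$ and $N-n=g(n)$. Theorem~\ref{extremal} gives the
restrictions on $d$ and $n$, and it shows that $\A_p$ is equivalent to
$\He_m(\F)$ for all $p\in U$. By Lemma~\ref{tight}, Proposition~\ref{rigid}
applies to the restriction of $f$ to $U$. Choose a projective Veronese
submanifold $\mathcal V$ which contains the image of some non-empty open set.
Let $M_0$ be the set of points of $M$ having a neighborhood that is mapped
into $\mathcal V$.

We claim that the open set $M_0$ is closed. Let $p$ be in its closure. By
continuity, $f(p)\in\mathcal V$, and $f$ has at $p$ the same tangent space and
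second fundamental form as $\mathcal V$. A Veronese submanifold lies in a
sphere, so at each point it has a tangent hyperplane with definite Hessian,
and this property is projectively invariant. Hence $p\in U$. By
Proposition~\ref{rigid}, a neighborhood of $p$ is mapped onto an open subset
of some projective Veronese submanifold. This neighborhood meets $M_0$, so
that submanifold is $\mathcal V$ by Remark~\ref{unique}. Thus $p\in M_0$, as
claimed.

It follows that $M_0=U=M$ and that $f:M\to\mathcal V$ is a covering map. If
two distinct points had the same image, a function with a nondegenerate
minimum at one of them would have one at the other. A nearby Morse function in
$S$ would then have two local minima, contrary to tightness. So $f$ is an
embedding onto $\mathcal V$.

It remains to replace the projective equivalence by an affine one. Let $J$ be
the Jordan algebra of Hermitian matrices of order $m+1$ over $\F$, and let
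$\phi:\PP(J)\to\R P^N$ be a projective map taking the Veronese submanifold
onto $\mathcal V$. The hyperplane at infinity corresponds under $\phi$ to
$H^\perp$ for some $H\in J$. Since $\mathcal V\subset\R^N$, the function
$\langle H,\cdot\rangle$ has no zero on the connected set of idempotents of
trace one. By the spectral theorem we may assume that $H$ is positive
definite. The group of linear automorphisms of the cone of positive definite
matrices is closed under adjoints and transitive on that cone, and it permutes
the rays through the idempotents of trace one~\cite{FK}. Composing $\phi$ with
a member of this group, we can arrange that $H$ is the identity matrix. Then
$\phi$ is affine, and part~2 is proved.

For the converse, the $\Z_2$-homology of $\F P^m$ vanishes in degrees
$1,\ldots,d-1$, the Veronese submanifolds are tight~\cite{TK,Ku2}, and affine
transformations preserve tightness. \EPf

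\begin{rmk}
The proofs of parts 1 and 2 use only that each Morse height function has a
single local minimum and no critical point of index $1,\ldots,d-1$. In
particular, these two parts hold with any field in place of $\Z_2$.
\end{rmk}

\section{Construction of tight almost symmetric submanifolds}
\label{construction}

We now show that the extremal codimension is essential for the rigidity. Let
$m\geq2$, with $m\leq3$ if $\F=\Oc$, and put $n=dm$. Let $V_1$ be the space of
traceless Hermitian matrices of order $m$ over $\F$, with its s-representation
of a compact connected group $K$. The traceless parts of the idempotents of
trace one form a symmetric orbit $Kv\cong\F P^{m-1}$, which has codimension
$g(n-d)$ in $V_1$.

Let $w$ be a unit vector in $\R^d$. Take a closed embedded curve $L$ with
nowhere vanishing curvature in the half-plane $\{aw+sv:s>0\}$, passing through
$v$. If $d\geq2$, suppose that $L$ is symmetric about the axis $\R v$. Put
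$M=KL$ if $d=1$, and $M=(SO(d)\times K)L$ if $d\geq2$. By parts 1 and 2 of
\cite[Theorem~1.1]{GO2}, $M$ is a full irreducible almost symmetric
submanifold of $\R^d\oplus V_1$.

\begin{prop}
The submanifold $M$ is diffeomorphic to $S^d\times\F P^{m-1}$, satisfies the
hypotheses of Theorem~\ref{main}, and has codimension $g(n-d)$.
\end{prop}

\Pf Let $\Sigma\subset\R^d\times(0,\infty)$ be the strictly convex
hypersurface obtained by rotating $L$ about the axis, or $L$ itself if $d=1$.
Then $M$ is the image of the embedding
\[ \Sigma\times Kv\to\R^d\oplus V_1,\qquad((y,s),\xi)\mapsto(y,s\xi). \]
This gives the diffeomorphism type, the vanishing of homology and the
codimension. Consider a height function
$\langle a,y\rangle+s\langle b,\xi\rangle$, where $a\neq0$ and $b$ has
distinct eigenvalues. Since $s>0$, at a critical point $\xi$ must be one of
the $m$ critical points of $\langle b,\cdot\rangle$ on $Kv$. For each of them,
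$(y,s)$ must be one of the two critical points of a nonzero linear function on
$\Sigma$. So a dense set of height functions has exactly $2m$ critical points,
and hence so does every Morse height function. This number is the total
$\Z_2$-Betti number of $M$, and the Morse inequalities imply tightness. \EPf

\medskip

These submanifolds depend on an arbitrary convex curve, so they form an
infinite-dimensional family even up to projective transformations. Note that
$g(n-d)/g(n)$ tends to $1$ as $n\to\infty$. We have not classified the tight
immersions whose codimension lies strictly between $g(n-d)$ and $g(n)$. Nor
have we found the optimal bound for the pairs $(n,d)$ where
Theorem~\ref{main} excludes equality.

\section{Appendix: Uniqueness of extremal spaces of forms}

We settle the case of equality in Corollary~\ref{bound}. The argument is pure
linear algebra. It uses Hurwitz's theorem in the following form: a bilinear
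map $\R^d\times\R^d\to\R^d$ that multiplies norms is, up to isometries of the
three spaces, the multiplication of $\R$, $\C$, $\Q$ or $\Oc$.

\begin{thm}\label{extremal}
Let $\A$ be a $d$-admissible space of forms on a vector space $T$ of dimension
$n>d$, and suppose that $\dim\A=g(n)$. Then $n=dm$, either $d\in\{1,2,4\}$ or
$(d,m)=(8,2)$, and a linear isomorphism $T\cong\F^m$ carries $\A$ onto
$\He_m(\F)$, where $\dim_{\R}\F=d$.
\end{thm}

\Pf We argue by induction on $n$, with the notation of Lemma~\ref{face}. By
Corollary~\ref{bound}, $\dim E=d$ and $\dim\A_E=g(n-d)$. Moreover, for a fixed
unit vector $x_0\in E$, the map $\beta\mapsto\beta x_0$ is an isomorphism
$\B\to F^*$. Call a form on $E$ \emph{scalar} if it is a multiple of $I|_E$.

Let $A\in\A$ satisfy $A|_E=0$, put $\beta=\beta_A$, and let $B\in\A_E$ be
definite. In~(\ref{schur}) we then have $\lambda(t)=O(t^2)$, and
\begin{equation}\label{scalar}
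\beta^*\bigl(B+tA_F-\lambda(t)I_F\bigr)^{-1}\beta
\quad\text{is scalar for small $t$.}
\end{equation}
Taking the value and the derivative at $t=0$, we find that
\begin{equation}\label{two}
\beta^*B^{-1}\beta\quad\text{and}\quad\beta^*B^{-1}A_FB^{-1}\beta
\quad\text{are scalar.}
\end{equation}
Every member of $\B$ arises from such an $A$. We claim:
\begin{enumerate}
\item[(i)] There are isometric identifications $E=\F$ and $F=\F^{m-1}$, for a
suitable inner product on $F$, under which $\A_E=\He_{m-1}(\F)$ and $\B$
consists of the maps $x\mapsto wx$ with $w\in\F^{m-1}$. If $\F=\Oc$, then
$m=2$. Here $\He_1(\F)$ means the multiples of $|x|^2$.
\item[(ii)] Let $0\neq\beta\in\B$, and let $Q$ be a form on $F$ such that
$\beta^*B^{-1}QB^{-1}\beta$ is scalar for all definite $B\in\A_E$. Then
$Q\in\A_E$.
\end{enumerate}

Suppose first that $n=2d$. Then $\A_E=\R B_0$, and we use $B_0$ as the inner
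product on $F$. By~(\ref{two}), $|\beta x|=|\beta x_0|\,|x|$ for all
$\beta\in\B$ and $x\in E$. Hurwitz's theorem gives~(i), and (ii) holds because
each nonzero $\beta$ is a similarity of $E$ onto $F$.

Suppose next that $n>2d$. By Lemma~\ref{face}(a) and the induction hypothesis,
$F=\F^{m-1}$ and $\A_E=\He_{m-1}(\F)$, where $m\geq3$. We identify $F^*$ with
$F$ by the standard inner product. By~(H2), the inverses of the definite
members of $\A_E$ span $\A_E$. So~(\ref{two}) says that $\epsilon_{\beta x}$
is the same for all unit vectors $x\in E$. By~(H1), $\beta x$ lies on the line
of $\beta x_0$, and $|\beta x|=|\beta x_0|\,|x|$.

For $x\in E$, define a linear map $\tau_x:F\to F$ by
$\tau_x(\beta x_0)=\beta x$. It preserves every line. Since it preserves the
coordinate axes and the diagonals of the coordinate planes, it acts on each
coordinate by one and the same real linear map $\varphi:\F\to\F$. Since it
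preserves the lines $\{(ay,y,0,\ldots,0):y\in\F\}$, we have
$\varphi(ay)=a\varphi(y)$ for all $a,y\in\F$. Hence $\varphi$ is the right
multiplication by $\mu(x)=\varphi(1)$, and $(ay)\mu(x)=a(y\mu(x))$ for all $a$
and $y$. The map $\mu:E\to\F$ is a linear isometry, and therefore it is onto.
This shows that $\F$ is associative, and the identification of $E$ with $\F$
by $\mu$ proves~(i).

For (ii), write $\beta x=wx$. The assumption says that $Q((Hw)x)=Q(Hw)$ for
all unit scalars $x$ and all positive definite Hermitian matrices $H$. Every
$z\in F$ such that $w^*z$ is real and positive has the form $Hw$. Indeed, we
can take $H=zz^*/(w^*z)+P$, where $P$ is the orthogonal projection onto
$(w\F)^\perp$. Every $z$ with $w^*z\neq0$ differs from such a vector by a unit
scalar. By continuity, $Q$ is invariant under right multiplication by unit
scalars, and $Q\in\A_E$ by~(H2). The claim is proved.

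Now let $A\in\A$ satisfy $A|_E=0$. If $\beta_A=0$, then $A\in\A_E$. Otherwise
$A_F\in\A_E$ by~(\ref{two}) and~(ii). In either case the quadratic form of $A$
on $E\oplus F$ is
\[ (x,y)\mapsto 2\langle y,wx\rangle+A_F(y)
=2\sum_i\langle y_i\bar x,w_i\rangle+A_F(y), \]
and it belongs to $\He_m(\F)$.

Finally we deal with $I$. By what we have just seen, there is $A\in\A$ with
$A|_E=0$, $A_F=0$ and $\beta=\beta_A\neq0$. For this $A$ and any definite
$B\in\A_E$, equation~(\ref{schur}) shows that $\lambda(t)<0$ for small
$t\neq0$. So~(\ref{scalar}) says that $\beta^*(B+sI_F)^{-1}\beta$ is scalar
for all small $s\geq0$. Differentiating at $s=0$ and using~(ii), we get
$I_F\in\A_E$, and hence $I\in\He_m(\F)$. By Lemma~\ref{face}(c), $\A$ is
spanned by $I$ and the forms that restrict to zero on $E$. Therefore
$\A\subset\He_m(\F)$, and the two spaces have the same dimension. \EPf

\end{document}
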